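\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\I{\mathrm i}
\def\eps{\varepsilon}
\def\bi{\mathbf i}
\def\bk{\mathbf k}
\def\bl{\mathbf l}
\def\M{\mathcal M}
\def\vt{\mathbin{\bar\otimes}}
\def\id{\operatorname{id}}
\def\ev{\operatorname{ev}}
\def\wt{\operatorname{wt}}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\sgn{\operatorname{sgn}}

\begin{document}

\title[Quantum tori and Haar weights]{Quantum tori, Haar weights, and totally positive quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

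\begin{abstract}
We quantize the totally positive part of a split real simple Lie group of arbitrary type as a locally compact quantum group in the sense of Kustermans and Vaes, for every $q=e^{\pi\I b^2}$ with $b>0$. Such quantizations were known in the classical types~\cite{DSSV,DJM26}. Our construction is uniform, covers $E_6$, $E_7$, $E_8$, $F_4$ and $G_2$, and also applies to Borel, parabolic and Levi subgroups. The Haar weights are explicit twisted traces. Their invariance is proved by implementing translations inside the quantum torus of a double Bruhat cell, in a way that resembles a construction of~\cite{SS17}.
\end{abstract}

\maketitle

\section*{Introduction}

A central problem in the operator algebraic theory of quantum groups is to integrate the Drinfeld--Jimbo deformations of non-compact simple Lie groups to locally compact quantum groups~\cite{KV03}. One has to produce a von Neumann algebra, a coassociative comultiplication on it, and left and right Haar weights. For a split real group $G$ the deformation parameter lies on the unit circle, and the coproducts of the generators have delicate self-adjointness properties, as one sees already for the quantum $ax+b$ group~\cite{WZ02}. These difficulties become tractable for positive generators, which is the premise of the program of Frenkel and Ip~\cite{FI14}. The object to be quantized is then Lusztig's totally positive part $G_{>0}$. Rank one was studied by Ip~\cite{Ip13}. De Commer, Schrader, Shapiro and Voigt~\cite{DSSV} solved the problem in type $A$, and De Commer, Janssens and Malfait~\cite{DJM26} treated the classical types; see also the recent account in~\cite{IT26}. We know of no earlier construction in any exceptional type.

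In this paper we solve the problem for all $G$ and all $q=e^{\pi\I b^2}$, $b>0$, by an argument that does not distinguish between Dynkin types. More generally, we attach a locally compact quantum group to any two sets $J,J'$ of simple roots, not both empty, see Theorem~\ref{main}. Its von Neumann algebra is generated by quantized factorization parameters. Its Haar weights are obtained from the canonical trace by inserting the exponential of an explicit linear form, built from the vector $\rho+b^{-2}\rho^\vee$.

Our argument has a parallel in the work of Schrader and Shapiro~\cite{SS17}. They identify torus invariants in the Heisenberg double of the quantum Borel subalgebra with quantized functions on a Bruhat cell, and so realize $U_q(\g)$ in the quantum torus of the big double Bruhat cell. In their formulas the generators are built from ratios of minors, such as $\Delta^{\omega_j}_{s_j,w_0}(\Delta^{\omega_j}_{1,w_0})^{-1}$. Classically, this ratio is the inverse of the first factorization parameter for a reduced word beginning with $j$. Thus the operators that generate translations are themselves functions on the cell, up to Cartan factors. This fact has an analytic counterpart in our setting. In a suitable chart, and after one Cartan generator is adjoined, translation by a simple root subgroup is conjugation by a Gaussian and a single quantum dilogarithm, acting on one degree of freedom. The Haar weight becomes a quantum trace, and its invariance becomes a Fourier transform identity on the line. Since each simple root is treated in its own chart, we never need a formula for the multiplicative unitary.

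Several ingredients are borrowed. The charts and the changes of charts are those of Fock and Goncharov~\cite{FG06}. To compare changes of charts we combine their theorem on trivial cluster transformations~\cite{FG09} with results of Cao--Li~\cite{CL20} and Cao--Keller--Qin~\cite{CKQ24}. The idea of obtaining a Haar weight as a twisted trace is due to Woronowicz~\cite{Wor03}, and Lemma~\ref{rank-one} is a version of the tetrahedral symmetry of Kashaev's operator~\cite{AK14}. The algebraic step in Proposition~\ref{borel}(2) follows Berenstein's proof of Feigin's conjecture~\cite{Ber96}. No results of~\cite{DSSV,DJM26} are used.

Some natural questions are not addressed here. We do not study the unitary duals of our quantum groups, and we do not match our normalizations with those of~\cite{DSSV,DJM26}. We show that the Borel quantum group is generated by its Chevalley generators only for irrational $b^2$. All other results hold for every $b$.

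Section 1 collects the Poisson geometry of factorization parameters, and Section 2 is a dictionary between the classical and quantum objects. Section 3 recalls quantum tori and proves that a quantum cluster coordinate is determined by its classical counterpart. The comultiplication is constructed in Section 4, and the invariant weights in Section 5. The main results appear in Section 6, and Section 7 works out the case $\g=\mathfrak{sl}_2$.

\section{Poisson geometry}

This section follows~\cite{FG06}, except for the last subsection, which introduces the densities of our Haar weights.

\subsection{Conventions}
Let $G$ be a split real simple group of adjoint type, with simple roots $\alpha_i$, $i\in I$. We identify its real Cartan subalgebra $\h$ with $\h^*$ by the invariant form for which short roots have square length $2$. Put $d_i=(\alpha_i,\alpha_i)/2$ and $\alpha_i^\vee=\alpha_i/d_i$. A \emph{letter} is an element of $I\sqcup-I$, and we set $\alpha_{-i}=-\alpha_i$, $d_{-i}=d_i$. For a letter $i$, let $g_i(t)$ be the standard one-parameter subgroup of the root $\alpha_i$. Fix $b>0$ and put
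$$
q=e^{\pi\I b^2},\qquad \hbar=2\pi b^2,\qquad \varrho=\rho+b^{-2}\rho^\vee,
$$
so that $(\varrho,\alpha_i)=d_i+b^{-2}$ for $i\in I$.

\subsection{Seeds}
A \emph{seed} is a finite-dimensional real vector space $\Lambda$ with a skew form $\{\,,\}$, a basis $(x_v)$, positive integers $d_v$, and a set of \emph{frozen} vertices $v$. The numbers $\epsilon_{uv}=\{x_u,x_v\}/d_u$ must be integers unless both $u$ and $v$ are frozen. We regard the $x_v$ as coordinates on the Poisson manifold $\Lambda^*$. The \emph{mutation} at an unfrozen vertex $u$ replaces them by
\begin{equation}\label{mut}
x'_v=\bar x_v-\epsilon_{uv}\log(1+e^{x_u}),\qquad
\bar x_v=\begin{cases}-x_u,&v=u,\\ x_v+\max(\epsilon_{uv},0)\,x_u,&v\ne u.\end{cases}
\end{equation}
The $x'_v$ have the same brackets as the $\bar x_v$ and form a new seed. We call $x'_v\mapsto\bar x_v$ the \emph{linear part} of the mutation. It preserves the span of the unfrozen coordinates. A \emph{cluster coordinate} is a coordinate of any seed obtained by a sequence of mutations.

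\subsection{Words}
For a word $\bi=(i_1,\dots,i_m)$, let $\Lambda_\bi$ be the space of linear functions of $(a_1,\dots,a_m,h)\in\R^m\times\h$, and put
$$
\ev_\bi(a,h)=g_{i_1}(e^{a_1})\cdots g_{i_m}(e^{a_m})\,e^h\in G.
$$
This map is Poisson for the standard Poisson--Lie structure on $G$, suitably normalized, and the bracket
\begin{equation}\label{bracket}
\{a_k,a_l\}=\tfrac12(\alpha_{|i_k|},\alpha_{i_l})\quad(k<l),\qquad
\{a_k,(\xi,h)\}=\tfrac12(\alpha_{|i_k|},\xi),
\end{equation}
in which the components of $h$ commute. The weight for left multiplication by the Cartan subgroup is the linear map
$$
\wt\colon\Lambda_\bi\to\h,\qquad a_k\mapsto\alpha_{i_k},\qquad(\xi,h)\mapsto\xi.
$$

For $j\in I$, let $k_1<\dots<k_n$ be the positions of the letters $\pm j$. Put $\lambda_0=0$, $\lambda_s=\sgn(i_{k_s})a_{k_s}$ for $1\le s\le n$, and $\lambda_{n+1}=(\alpha_j,h)$. The \emph{$j$-th row} consists of the coordinates
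$$
x_{j,s}=\lambda_{s+1}-\lambda_s,\qquad 0\le s\le n.
$$
They make $\Lambda_\bi$ a seed, with $d_{(j,s)}=d_j$ and with the first and last vertex of each row frozen. Note that $\wt(x_{j,s})=\delta_{s,0}\,\alpha_j$.

Multiplication in $G$ corresponds to concatenation of words. Write $h',h''$ for the Cartan variables of two words $\bk,\bl$. Define
$$
\iota\colon\Lambda_{\bk\bl}\longrightarrow\Lambda_\bk\oplus\Lambda_\bl
$$
by fixing the parameters of the letters of $\bk$, sending the parameter $a$ of a letter $i$ of $\bl$ to $a+(\alpha_i,h')$, and sending $h$ to $h'+h''$. This map is injective, preserves brackets, and is associative. In each row it sends the coordinate at the junction to the sum of the last coordinate for $\bk$ and the first one for $\bl$, and it fixes the other coordinates.

\subsection{Moves}
A \emph{move} is one of the following operations on consecutive letters of a word:
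\begin{enumerate}
\item[(a)] a braid relation among letters of the same sign;
\item[(b)] the exchange of two letters of opposite signs;
\item[(c)] the replacement of $(i,i)$ by $(i)$.
\end{enumerate}

\begin{theorem}[{\cite[Section 3]{FG06}}]\label{moves}
Each move $\bk\to\bk'$ is realized by a sequence of mutations of $\Lambda_\bk$. The sequence depends only on the letters involved, and uses only unfrozen vertices lying between them. In case (c) it is a single mutation, after which the mutated vertex is deleted. The resulting seed is $\Lambda_{\bk'}$, the first and last vertices of each row keep their places, and $\ev_{\bk'}$ of the new coordinates equals $\ev_\bk$ of the old ones.
\end{theorem}

We call a sequence of moves a \emph{chain} and write $c\colon\bk\rightsquigarrow\bk'$.

\begin{notation}
From now on we fix $J,J'\subset I$, not both empty, and use only letters from $J\sqcup-J'$. Let $w_J$ be the longest element of the Weyl group of $J$. A word is \emph{maximal} if it is a shuffle of a reduced word for $w_J$ and the negative of a reduced word for $w_{J'}$.
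\end{notation}

Any two maximal words are related by moves (a) and (b), and every letter begins some maximal word. Hence for $\bi$ maximal and $\bk$ arbitrary there is a chain $\bk\bi\rightsquigarrow\bi$. By~\cite{Lus94,FZ99}, the map $\ev_\bi$ is injective for maximal $\bi$. Its image is a semigroup $G_{>0}^{J,J'}$ that does not depend on $\bi$. For $J=J'=I$ it is $G_{>0}$, and for $J=I$, $J'=\emptyset$ it is the totally positive part of a Borel subgroup.

\subsection{Balanced forms}

\begin{defn}
A form $L\in\Lambda_\bi$ is \emph{balanced} if $\wt(L)=0$ and $\{a_k,L\}=-(\varrho,\alpha_{i_k})$ for all $k$.
\end{defn}

\begin{lemma}\label{bal-moves}
A balanced form commutes with all unfrozen coordinates. The linear parts of moves (a) and (b) take balanced forms to balanced forms.
\end{lemma}

\begin{proof}
The first condition says that $L$ does not involve the coordinates $x_{j,0}$. The second says that $\{x_{j,s},L\}=-\delta_{s,0}(\varrho,\alpha_j)$ for every vertex that is not last in its row. This gives the first claim. Neither condition is affected when we change the sign of an unfrozen basis vector and add multiples of it to the others.
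\end{proof}

Choose reduced words $(i_1,\dots,i_m)$ for $w_J$ and $(j_1,\dots,j_n)$ for $w_{J'}$. We call the maximal word $(i_1,\dots,i_m,-j_n,\dots,-j_1)$ \emph{sorted}, and write its evaluation map as
\begin{equation}\label{sorted}
g_{i_1}(e^{a_1})\cdots g_{i_m}(e^{a_m})\;e^h\;g_{-j_n}(e^{c_n})\cdots g_{-j_1}(e^{c_1}).
\end{equation}
Thus the parameter of the letter $-j_l$ is $c_l-(\alpha_{j_l},h)$. By~\eqref{bracket}, the $c_l$ commute with the $a_k$, and $(c_1,\dots,c_n,h)$ have the brackets of the word $(j_1,\dots,j_n)$. Put
$$
A=\sum_{k=1}^m(\varrho,s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}^\vee)\,a_k,\qquad
C=\sum_{l=1}^n(\varrho,s_{j_1}\cdots s_{j_{l-1}}\alpha_{j_l}^\vee)\,c_l,
$$
and, with $\sigma=\varrho-w_J\varrho$ and $\sigma'=\varrho-w_{J'}\varrho$,
\begin{equation}\label{LR}
L=A+C-(\sigma,h),\qquad R=A+C-(\sigma',h).
\end{equation}

\begin{prop}\label{bal-exists}
The form $L$ is balanced, and $\{(\xi,h),L\}=-\frac12(\xi,\sigma+\sigma')$ for all $\xi\in\h$.
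\end{prop}

\begin{proof}
The map $-w_J$ permutes the simple roots in $J$ and preserves their lengths. Hence for $i\in J$ we have $(\alpha_i,\varrho+w_J\varrho)=0$, that is, $(\alpha_i,\sigma)=2(\alpha_i,\varrho)$.

Let $\xi_k=s_{i_k}\cdots s_{i_1}\varrho$, and let $r_k$ be the coefficient of $a_k$ in $A$. Then $\xi_{k-1}-\xi_k=r_k\alpha_{i_k}$, so $\sum r_k\alpha_{i_k}=\sigma$. Since $(\alpha_{i_k},\xi_{k-1}+\xi_k)=0$, we also get
$$
\{a_k,A\}=\tfrac12\bigl(\alpha_{i_k},(\xi_k-\xi_m)-(\xi_0-\xi_{k-1})\bigr)=-\tfrac12(\alpha_{i_k},\varrho+w_J\varrho)=0.
$$
The same statements hold for $C$ and $J'$, and the formula for $\{(\xi,h),L\}$ follows. As $\wt(c_l)=0$, we have $\wt(L)=\sigma-\sigma=0$. Finally,
\begin{align*}
\{a_k,L\}&=-\tfrac12(\alpha_{i_k},\sigma)=-(\varrho,\alpha_{i_k}),\\
\{c_l-(\alpha_{j_l},h),L\}&=-\tfrac12(\alpha_{j_l},\sigma)+\tfrac12(\alpha_{j_l},\sigma+\sigma')=-(\varrho,\alpha_{-j_l}).\qedhere
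\end{align*}
\end{proof}

\section{A dictionary for the quantum part}

The table lists the objects of Section 1 next to their quantizations.

\begin{center}
\begin{tabular}{c||c}
Poisson geometry & Operator algebras\\ \hline\hline
parameter space of a word $\bk$ & von Neumann algebra $M_\bk$\\ \hline
chain $c\colon\bk\rightsquigarrow\bk'$ & $c^*\colon M_{\bk'}\to M_\bk$\\ \hline
semigroup $G^{J,J'}_{>0}$ & $(M,\Delta)$\\ \hline
left multiplication by $g_j(t)e^h$ & $\delta_j\colon M\to M_{(j)}\vt M$\\ \hline
measure $e^L\,da\,dh$ & weight $\tr_L$
\end{tabular}
\end{center}

The comultiplication is an iterate of the maps $\delta_j$, so it is enough to prove that $\tr_L$ is invariant under each of them. The rank one calculation requires exactly that $L$ be balanced. The summand $b^{-2}\rho^\vee$ of $\varrho$ has no limit as $b\to0$, in keeping with the fact that the classical object is only a semigroup.

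\section{Preliminaries on quantum tori}

\subsection{Conventions}
We refer to~\cite{Tak03} for weights and crossed products. Recall that a normal weight is a sum of normal positive functionals, so it commutes with integrals of positive elements.

Following~\cite{KV03}, a \emph{locally compact quantum group} is a von Neumann algebra $M$ with a coassociative normal unital $*$-homomorphism $\Delta\colon M\to M\vt M$ that admits a left and a right Haar weight. A left Haar weight is a normal semifinite faithful weight $\mu$ such that
$$
\mu\bigl((\omega\otimes\id)\Delta(x)\bigr)=\mu(x)
$$
for all normal states $\omega$ and all $x\ge0$ with $\mu(x)<\infty$. For a right Haar weight one uses $\id\otimes\omega$ instead.

\subsection{Weyl algebras}
For a real vector space $\Lambda$ with a skew form, let $\M(\Lambda)$ be the twisted group von Neumann algebra on $L^2(\Lambda)$ generated by unitaries $e^{\I\ell}$, $\ell\in\Lambda$, with
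$$
e^{\I\ell}e^{\I\ell'}=e^{-\I\hbar\{\ell,\ell'\}/2}e^{\I(\ell+\ell')}.
$$
Each $\ell$ is thereby a self-adjoint operator, and $[\ell,\ell']=\I\hbar\{\ell,\ell'\}$. Injective bracket-preserving linear maps induce normal embeddings, and orthogonal sums give tensor products.

By the Stone--von Neumann theorem, $\M(\Lambda)\simeq B(L^2(\R^n))\vt L^\infty(\R^{n'})$. The operator trace and Lebesgue measure define a trace $\tr$. Up to a scalar, it is the only normal semifinite faithful trace invariant under all \emph{shifts} $\ell\mapsto\ell+\chi(\ell)$, $\chi\in\Lambda^*$. For $L\in\Lambda$, let $\tr_L$ be the normal semifinite faithful weight with density $e^L$ with respect to $\tr$.

\subsection{The quantum dilogarithm}
For $d>0$ put $\beta=db^2$ and
$$
\varphi_d(t)=\exp\left(\frac14\int_{\R+\I0}\frac{e^{-\I ts/\pi}}{\sinh(s)\sinh(\beta s)}\frac{ds}{s}\right).
$$
This is Faddeev's function with parameter $\sqrt\beta$ and argument $t/2\pi\sqrt\beta$. We need the following properties, see~\cite[Appendix]{FKV01}. The function $\varphi_d$ has modulus one on $\R$, its inverse is holomorphic in the upper half-plane, and
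\begin{equation}\label{inv}
\varphi_d(t)\varphi_d(-t)=\varphi_d(0)^2e^{\I t^2/4\pi\beta},\qquad
\varphi_d(t-\pi\I\beta)=(1+e^t)\varphi_d(t+\pi\I\beta).
\end{equation}
For $\eps=\pm1$, define distributions $\psi_\eps$ by $\varphi_d(t)^\eps=\int\psi_\eps(s)e^{\I st}ds$. The Fourier transform formulas for $\varphi_d^{\pm1}$ give
\begin{equation}\label{fourier}
\psi_{-\eps}(s)=e^{\eps(\pi\I\beta s^2-\pi(1+\beta)s)}\,\psi_\eps(s).
\end{equation}
If $\{\ell,\ell'\}=d$, we put $e^\ell\dotplus e^{\ell'}=\varphi_d(\ell'-\ell)\,e^\ell\,\varphi_d(\ell'-\ell)^{-1}$. By the difference equation in~\eqref{inv}, this is a positive self-adjoint extension of $e^\ell+e^{\ell'}$.

\subsection{Quantum mutations}
Let $\Lambda$ be a seed. The quantum version of~\eqref{mut} is
\begin{equation}\label{qmut}
x'_v=\varphi_{d_u}(x_u)\,\bar x_v\,\varphi_{d_u}(x_u)^{-1}
=\varphi_{d_u}(-x_u)^{-1}\,(\bar x_v-\epsilon_{uv}x_u)\,\varphi_{d_u}(-x_u).
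\end{equation}
The two expressions agree by~\eqref{inv}. The linear forms in them are the asymptotics of~\eqref{mut} as $x_u\to-\infty$ and $x_u\to+\infty$ respectively. Formula~\eqref{qmut} defines an isomorphism from the algebra of the new seed onto $\M(\Lambda)$, namely the linear part followed by an inner automorphism. By iteration, every sequence of mutations produces a family of self-adjoint operators affiliated with $\M(\Lambda)$.

Let $\mathcal A$ be the cluster algebra with principal coefficients~\cite{FZ07} of the square matrix $(\epsilon_{uv})$, with the entries between frozen vertices replaced by zero. These entries play no role in~\eqref{mut}. We use three known results, all valid for skew-symmetrizable matrices.

\begin{theorem}\label{known}
\begin{enumerate}
\item \cite[Section 5]{FG09} Suppose that a sequence of mutations at unfrozen vertices returns the initial seed of $\mathcal A$ to itself, up to a permutation of the vertices. Then the operators it produces are the initial $x_v$, permuted in the same way.
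\item \cite{CL20} The seeds of $\mathcal A$ containing a given set of cluster variables form a connected subgraph of the exchange graph.
\item \cite{CKQ24} A cluster monomial in non-initial cluster variables is determined by its $F$-polynomial.
\end{enumerate}
\end{theorem}

Part (1) expresses the fact that the unitary intertwiner of a trivial cluster transformation is a scalar; see also~\cite{KN11,GS19}. Because move (c) deletes vertices, we need a version of it for a single coordinate.

\begin{prop}\label{rigid}
If two cluster coordinates, obtained by possibly different sequences of mutations, coincide as functions on $\Lambda^*$, then the corresponding self-adjoint operators coincide.
\end{prop}

\begin{proof}
We may take one of the two seeds as the initial seed. Thus suppose that $x'_{v'}=x_v$ as functions, where primes refer to the other seed. Put $X_u=e^{x_u}$, and let $F_u$ be the $F$-polynomial of the cluster variable at the vertex $u$ of the primed seed. By the separation formula~\cite[Proposition 3.13]{FZ07},
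$$
X'_{v'}=(\text{a Laurent monomial in the }X_u)\cdot\prod_uF_u(X)^{\epsilon'_{uv'}}.
$$
No $F_u$ is divisible by a variable~\cite[Proposition 5.2]{FZ07}, so the product equals $1$. Let $S$ be the set of vertices of the primed seed that carry initial cluster variables. It contains the frozen vertices, and $F_u=1$ for $u\in S$. Separating positive and negative exponents and applying Theorem~\ref{known}(3), we find that
$$
\{x'_u,x'_{v'}\}=0\qquad\text{for all }u\notin S.
$$

By Theorem~\ref{known}(2), we can return from the primed seed to the initial one, up to a permutation, by mutations at vertices outside $S$. By Theorem~\ref{known}(1), this sequence recovers the initial operators. The arguments of its quantum dilogarithms lie in the span of the $x'_u$ with $u\notin S$, so they commute with $x'_{v'}$. Therefore the operator $x'_{v'}$ is a linear combination of the initial operators, with coefficients given by the linear parts of the mutations. For the same reason, the function $x'_{v'}$ is the same combination of the initial functions. By assumption, this combination is $x_v$.
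\end{proof}

\section{The comultiplication}

Put $M_\bk=\M(\Lambda_\bk)$. Concatenation gives normal embeddings $\iota\colon M_{\bk\bl}\to M_\bk\vt M_\bl$. By Theorem~\ref{moves} and~\eqref{qmut}, a chain $c\colon\bk\rightsquigarrow\bk'$ gives a normal unital embedding $c^*\colon M_{\bk'}\to M_\bk$. It is an isomorphism if $c$ uses only moves (a) and (b).

The same chain can be performed inside a longer word, and
\begin{equation}\label{local}
\iota\circ(c\bl)^*=(c^*\otimes\id)\circ\iota,\qquad \iota\circ(\bl c)^*=(\id\otimes c^*)\circ\iota.
\end{equation}
Indeed, the mutated coordinates are unfrozen in $\Lambda_\bk$. They are fixed by $\iota$ and commute with $\Lambda_\bl$, so in~\eqref{qmut} a junction coordinate changes only through its summand in $\Lambda_\bk$.

\begin{lemma}\label{coherence}
If $\bi$ is maximal, then all chains $c\colon\bk\rightsquigarrow\bi$ give the same map $c^*$.
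\end{lemma}

\begin{proof}
Instead of deleting a vertex in move (c), keep it and never mutate at it again. This does not affect the other coordinates. Hence, for each coordinate $x_v$ of $\Lambda_\bi$, the operator $c^*(x_v)$ corresponds to a cluster coordinate of $\Lambda_\bk$. As a function, this coordinate is $x_v\circ\ev_\bi^{-1}\circ\ev_\bk$, which does not depend on $c$. Now apply Proposition~\ref{rigid}.
\end{proof}

\begin{defn}
Fix a maximal word $\bi$ and put $M=M_\bi$. For a word $\bk$, choose a chain $c\colon\bk\bi\rightsquigarrow\bi$ and define
$$
\delta_\bk=\iota\circ c^*\colon M\longrightarrow M_\bk\vt M.
$$
We write $\Delta=\delta_\bi$, and $\delta_j=\delta_{(j)}$ for a letter $j$.
\end{defn}

By Lemma~\ref{coherence} and~\eqref{local}, these maps do not depend on $c$. For the same reason they are intertwined by the isomorphisms between the algebras of different maximal words.

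\begin{prop}\label{coassoc}
For all words $\bk,\bl$ and every chain $c\colon\bk\rightsquigarrow\bk'$ we have
\begin{equation}\label{iterate}
(\iota\otimes\id)\,\delta_{\bk\bl}=(\id\otimes\delta_\bl)\,\delta_\bk,\qquad (c^*\otimes\id)\,\delta_{\bk'}=\delta_\bk.
\end{equation}
In particular, $\Delta$ is coassociative.
\end{prop}

\begin{proof}
Compute $\delta_{\bk\bl}$ by a chain $\bk\bl\bi\rightsquigarrow\bk\bi\rightsquigarrow\bi$, and $\delta_\bk$ by a chain $\bk\bi\rightsquigarrow\bk'\bi\rightsquigarrow\bi$. The two identities then follow from~\eqref{local} and the associativity of $\iota$. For $c\colon\bi\bi\rightsquigarrow\bi$ they give
\[
(\Delta\otimes\id)\Delta=(\iota c^*\otimes\id)\,\delta_\bi=(\iota\otimes\id)\,\delta_{\bi\bi}=(\id\otimes\Delta)\Delta.\qedhere
\]
\end{proof}

The map $\delta_j$ is explicit in a chart adapted to $j$. Denote the variables of the word $(j)$ by $a_0$ and $h'$.

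\begin{lemma}\label{letter}
Suppose that $\bi$ begins with $j$. Put $\eps=\sgn(j)$ and $z=a_0-(\alpha_j,h')-a_1$. Then for $\ell\in\Lambda_\bi$,
$$
\delta_j(\ell)=\varphi_{d_j}(z)^{-\eps}\,\bigl(\ell+(\wt\ell,h')\bigr)\,\varphi_{d_j}(z)^{\eps}.
$$
\end{lemma}

\begin{proof}
Use the single move $j\bi\to\bi$ of type (c). It is the mutation at the coordinate $-\eps z$. Since $g_j(t)g_j(t')=g_j(t+t')$, it acts classically by $\ell\mapsto\ell+(\wt\ell,h')$, except that $a_1$ acquires the further summand $\log(1+e^z)$. This summand vanishes as $z\to-\infty$. The claim is therefore the first expression in~\eqref{qmut} if $\eps=-1$, and the second one if $\eps=1$.
\end{proof}

\section{Inner translations and invariant weights}

\subsection{One degree of freedom}
Let $\eps=\pm1$ and $d>0$. On $L^2(\R,dk)\otimes L^2(\R,dp)$ consider the operators
\begin{equation}\label{U}
y=\I\eps\hbar d\,\partial_k,\qquad a=\I\hbar\,\partial_p,\qquad U=e^{-\I kp/\hbar}\,\varphi_d(y-a)^\eps.
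\end{equation}
Put $\kappa=-\eps(d+b^{-2})$ and $Q=e^{\kappa p}$. Let $\Tr_Q$ be the weight on $B(L^2(\R,dp))$ with density $Q$.

\begin{lemma}\label{rank-one}
If $\omega$ is a normal state on $B(L^2(\R,dk))$, and $x\ge0$ satisfies $\Tr_Q(x)<\infty$, then
$$
\Tr_Q\bigl((\omega\otimes\id)(U^*(1\otimes x)U)\bigr)=\Tr_Q(x).
$$
\end{lemma}

\begin{proof}
The state $\omega$ is a sum of vector functionals, and $x$ is a sum of positive operators of rank one. So we may assume that $\omega$ is given by a vector $\xi$, and that $x=\eta\eta^*$ with $\eta$ in the domain of $Q^{1/2}$. Put $\eta_1=Q^{1/2}\eta$, so that $\Tr_Q(x)=\|\eta_1\|^2$. The argument of $\Tr_Q$ on the left is $S^*S$, where $S\zeta=(1\otimes\eta^*)U(\xi\otimes\zeta)$. We claim that $SQ^{1/2}$ extends to the Hilbert--Schmidt operator with kernel
\begin{equation}\label{kernel}
e^{-\I kp/\hbar}\,\varphi_d(k+y+a)^{-\eps}\,(\xi\otimes\bar\eta_1).
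\end{equation}
This function has norm $\|\xi\|\,\|\eta_1\|$, so the claim proves the lemma.

On a fixed vector in the domain of $Q^{1/2}$, both operators depend continuously on $\xi$, and on $\eta$ in the graph norm. We may therefore take $\xi,\eta\in C_c^\infty(\R)$. The operator $e^{\I s(y-a)}$ is the substitution $(k,p)\mapsto(k-\eps\hbar ds,\,p+\hbar s)$. Hence $SQ^{1/2}$ has the kernel
$$
e^{-\I kp/\hbar}\int\psi_\eps(s)\,e^{\kappa\hbar s/2}\,e^{\I ks}\,\xi(k-\eps\hbar ds)\,\bar\eta_1(p-\hbar s)\,ds,
$$
in which $\psi_\eps$ is paired with a compactly supported test function. Now
$$
e^{\I sk}e^{\I sy}e^{\I sa}=e^{\eps\pi\I\beta s^2}e^{\I s(k+y+a)},\qquad \kappa\hbar/2=-\eps\pi(1+\beta).
$$
By~\eqref{fourier}, the integral equals $\int\psi_{-\eps}(s)\,e^{\I s(k+y+a)}(\xi\otimes\bar\eta_1)\,ds$. This gives~\eqref{kernel}.
\end{proof}

\subsection{One letter}

\begin{prop}\label{one-letter}
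Let $L\in\Lambda_\bi$ be balanced, let $j$ be a letter, and let $\omega$ be a normal state on $M_{(j)}$. Then $\tr_L\bigl((\omega\otimes\id)\delta_j(x)\bigr)=\tr_L(x)$ for every $x\ge0$ in $M$ with $\tr_L(x)<\infty$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of the chart.} A move (a) or (b) acts by its linear part followed by an inner automorphism, and the latter fixes $L$ by Lemma~\ref{bal-moves}. By the same lemma, the move takes $\tr_L$ to a multiple of $\tr_{L'}$ with $L'$ balanced. So we may assume that $\bi$ begins with $j$. Put $d=d_j$ and $\eps=\sgn(j)$.

\emph{Step 2: removal of the center of $M_{(j)}$.} Write $h'=k\alpha_j/2d+h^\perp$ with $h^\perp\in\alpha_j^\perp$, and put $y=a_0-k$. Then $\{y,k\}=\eps d$ and $h^\perp$ is central, so $M_{(j)}=B(L^2(\R,dk))\vt L^\infty(\alpha_j^\perp)$. By Lemma~\ref{letter}, the fiber of $\delta_j$ over $h^\perp$ is the shift $\ell\mapsto\ell+(\wt\ell,h^\perp)$ of $M$, followed by
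$$
\delta^0\colon\ell\longmapsto\varphi_d(y-a_1)^{-\eps}\Bigl(\ell+\frac{(\wt\ell,\alpha_j)}{2d}\,k\Bigr)\varphi_d(y-a_1)^{\eps}.
$$
The shift preserves $\tr_L$, since $\wt L=0$. Disintegrating $\omega$ over $\alpha_j^\perp$, we reduce to the statement for $\delta^0$ and a normal state $\omega$ on $B(L^2(\R,dk))$.

\emph{Step 3: the translation becomes inner.} Let $\widetilde\Lambda=\Lambda_\bi\oplus\R p$, where $\{\ell,p\}=(\wt\ell,\alpha_j)/2d$, and let $N=\M(\widetilde\Lambda)$. Since $\{a_1,p\}=1$, formula~\eqref{U} with $a=a_1$ defines a unitary $U\in B(L^2(\R,dk))\vt N$. It satisfies $\delta^0(x)=U^*(1\otimes x)U$ for $x\in M$. Define
$$
\mathcal E(n)=(\omega\otimes\id)\bigl(U^*(1\otimes n)U\bigr),\qquad n\in N,
$$
and denote by $\widetilde\tr_L$ the weight on $N$ with density $e^L$.

Let $\Lambda^0\subset\widetilde\Lambda$ be the orthogonal complement of the plane spanned by $a_1$ and $p$. Then $N=B(L^2(\R,dp))\vt\M(\Lambda^0)$, and $U$ does not involve the factor $\M(\Lambda^0)$. Since $L$ is balanced, $\{L,p\}=0$ and $\{a_1,L\}=-(\varrho,\alpha_j)=\kappa$. Hence $L=\kappa p+L^0$ with $L^0\in\Lambda^0$, and up to a scalar
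$$
\widetilde\tr_L=\Tr_Q\otimes\tr_{L^0}.
$$
Write $\tr_{L^0}$ as a sum of normal positive functionals $\theta$, and apply Lemma~\ref{rank-one} to each $(\id\otimes\theta)(n)$. We obtain
\begin{equation}\label{onN}
\widetilde\tr_L(\mathcal E(n))=\widetilde\tr_L(n)\qquad\text{for }n\ge0\text{ with }\widetilde\tr_L(n)<\infty.
\end{equation}

\emph{Step 4: descent to $M$.} The algebra $N$ is the crossed product of $M$ by a one-parameter group of shifts. The dual action $\gamma_t$ fixes $M$ and sends $p$ to $p+t$. Let $T=\int\gamma_t\,dt$ be the associated operator-valued weight from $N$ to $M$. The dual weight $\tr\circ T$ is a trace invariant under all shifts. We may therefore normalize the trace on $N$ so that $\widetilde\tr_L=\tr_L\circ T$.

We have $(\id\otimes\gamma_t)(U)=e^{-\I kt/\hbar}U$, so $\mathcal E$ commutes with $\gamma_t$. Choose a bounded function $f\ge0$ with $\int f=1$, and put $n=x^{1/2}f(p)x^{1/2}$. Then $T(n)=x$ and $T(\mathcal E(n))=\mathcal E(x)$. Thus~\eqref{onN} reads $\tr_L(\mathcal E(x))=\tr_L(x)$, as required.
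\end{proof}

\subsection{Arbitrary words}

\begin{prop}\label{left}
If $L$ is balanced, then $\tr_L$ is a left Haar weight for $(M,\Delta)$.
\end{prop}

\begin{proof}
Let $\bi=(i_1,\dots,i_m)$, and let $M_{(i_k)}$ act faithfully and normally on a Hilbert space $H_k$. Concatenation embeds $M$ into $M_{(i_1)}\vt\cdots\vt M_{(i_m)}$, which acts on $H=H_1\otimes\dots\otimes H_m$. By~\eqref{iterate}, this embedding of the first factor turns $\Delta$ into
$$
(\id\otimes\delta_{i_m})\cdots(\id\otimes\delta_{i_2})\,\delta_{i_1}.
$$
Fix $x\ge0$ with $\tr_L(x)<\infty$. For $\zeta\in H$, let $\omega_\zeta$ be the vector functional and put
$$
F(\zeta)=\tr_L\bigl((\omega_\zeta\otimes\id)\Delta(x)\bigr).
$$
This is a lower semicontinuous quadratic form with values in $[0,\infty]$. Applying Proposition~\ref{one-letter} $m$ times gives $F(\zeta)=\tr_L(x)\|\zeta\|^2$ for elementary tensors $\zeta$. By polarization in each factor, the equality holds on the algebraic tensor product. Lower semicontinuity now shows that $F$ is bounded, hence continuous, so the equality holds on $H$. Finally, every normal state on $M$ is a sum of functionals $\omega_\zeta$.
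\end{proof}

\section{Main results}

Take $\bi$ sorted, and recall the forms $L$ and $R$ from~\eqref{LR}.

\begin{theorem}\label{main}
Let $G$ be a split real simple group of any type, let $b>0$, and let $J,J'\subset I$ be not both empty. Then the quantization $(M,\Delta)$ of $G^{J,J'}_{>0}$ is a locally compact quantum group, with left Haar weight $\tr_L$ and right Haar weight $\tr_R$. Its modular element and scaling constant are
$$
\delta=e^{(\sigma-\sigma',h)},\qquad \nu=\exp\bigl(\pi b^2(|\sigma'|^2-|\sigma|^2)\bigr).
$$
In particular, the quantization of $G_{>0}$ is a unimodular locally compact quantum group.
\end{theorem}

\begin{proof}
The comultiplication is coassociative by Proposition~\ref{coassoc}. The weight $\tr_L$ is left invariant by Propositions~\ref{bal-exists} and~\ref{left}.

For right invariance we use the transposition, the anti-automorphism of $G$ that fixes $e^h$ and exchanges $g_i(t)$ with $g_{-i}(t)$. Let $\bk^T$ be the word $\bk$ read backwards, with all signs changed. Transposition sends the parameter $a_k$ to $a_k-(\alpha_{i_k},h)$. By~\eqref{bracket}, it gives an isomorphism of seeds $\Lambda_{\bk^T}\to\Lambda_\bk$, which reverses each row and reverses concatenation.

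Let $(M^T,\Delta^T)$ be the pair attached to $(J',J)$ and $\bi^T$. For a coordinate $x_v$ of $\Lambda_\bi$, both $\Delta$ and the opposite of $\Delta^T$ produce a cluster coordinate of $\Lambda_{\bi\bi}$ equal to $x_v\circ\ev_\bi^{-1}\circ\ev_{\bi\bi}$. By Proposition~\ref{rigid}, the isomorphism $M^T\to M$ therefore reverses the comultiplication. In the coordinates~\eqref{sorted} it exchanges the $a$'s with the $c$'s. So it takes the left Haar weight of $M^T$ to a multiple of $\tr_R$, and $\tr_R$ is right invariant.

By~\cite{KV03}, $\delta$ and $\nu$ are determined by the Connes cocycle $[D\tr_R:D\tr_L]_t=\nu^{\I t^2/2}\delta^{\I t}$. In our case the cocycle is
$$
e^{\I tR}e^{-\I tL}=e^{\I\hbar t^2\{R,L\}/2}\,e^{\I t(R-L)}.
$$
Here $R-L=(\sigma-\sigma',h)$, and $\{R,L\}=\frac12(|\sigma'|^2-|\sigma|^2)$ by Proposition~\ref{bal-exists}.
\end{proof}

The next two propositions relate these quantum groups to the Drinfeld--Jimbo formulas. Let $\bi=(i_1,\dots,i_m)$ be a reduced word for $w_0$. Let $(M_+,\Delta_+)$ and $(M_-,\Delta_-)$ be the quantum groups of the two Borel subgroups, built from $\bi$ and $\bi^T$. If $j$ occurs in $\bi$ at the positions $k_1<\dots<k_n$, put
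$$
\mathbf E_j=\bigl(\cdots(e^{a_{k_1}}\dotplus e^{a_{k_2}})\dotplus\cdots\bigr)\dotplus e^{a_{k_n}},\qquad \mathbf K_j=e^{(\alpha_j,h)}.
$$
Thus $\mathbf E_j$ is a positive self-adjoint extension of $\sum_se^{a_{k_s}}$, the image of the $j$-th Chevalley generator under the Feigin homomorphism.

\begin{prop}\label{borel}
\begin{enumerate}
\item One has
$$
\Delta_+(\mathbf K_j)=\mathbf K_j\otimes\mathbf K_j,\qquad \Delta_+(\mathbf E_j)=\mathbf E_j\otimes1\dotplus\mathbf K_j\otimes\mathbf E_j.
$$
\item If $b^2$ is irrational, then the unitaries $\mathbf E_j^{\I t}$ and $\mathbf K_j^{\I t}$ generate $M_+$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For words in positive letters, $h$ commutes with all unfrozen coordinates and is unchanged by the moves. This gives the first formula.

Mutate the $j$-th row at the vertices $1,2,\dots,n-1$ in turn. Let $S_s$ be the $s$-th partial sum in the definition of $\mathbf E_j$. By induction using~\eqref{qmut}, after $s-1$ steps the vertices $0$ and $s$ carry $\log S_s$ and $\lambda_{s+1}-\log S_s$, whose bracket is $d_j$. At the end, the two frozen vertices carry $\log\mathbf E_j$ and $\log\mathbf K_j-\log\mathbf E_j$.

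Do this in both halves of the word $\bi\bi$, and then mutate at the junction. The first vertex now carries $\log(\mathbf E_j\otimes1\dotplus\mathbf K_j\otimes\mathbf E_j)$. The operator $\Delta_+(\log\mathbf E_j)$ also corresponds to a cluster coordinate of $\Lambda_{\bi\bi}$. Classically, both equal the logarithm of the $j$-th additive character of the unipotent part of $\ev_{\bi\bi}$. They coincide by Proposition~\ref{rigid}.

(2) Let $\mathcal W\subset L^2(\Lambda_\bi)$ be the span of the products of a fixed Gaussian with polynomials and exponentials of complex linear functions. It is an invariant core for every $e^\ell$. Let $\mathbb T$ be the algebra of operators on $\mathcal W$ generated by the $e^{\pm a_k}$. Suppose that a bounded operator $B$ commutes with all $\mathbf E_j^{\I t}$, and put
$$
\mathbb T_B=\{Y\in\mathbb T\mid\langle BY\xi,\eta\rangle=\langle B\xi,Y^*\eta\rangle\text{ for all }\xi,\eta\in\mathcal W\}.
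$$
This is a subalgebra containing the sums $\sum_se^{a_{k_s}}$. Together with any monomial, it contains the inverse monomial.

We use two facts from~\cite{Ber96}. They specialize to every $q$ that is not a root of unity, since the Hopf pairing remains non-degenerate there~\cite[8.30]{Jan96}. First, the algebra generated by the above sums consists of the elements
$$
\sum_{r_1,\dots,r_m\ge0}c_r\,f(E_{i_1}^{r_1}\cdots E_{i_m}^{r_m})\,e^{r_1a_1}\cdots e^{r_ma_m},
$$
where $f$ runs over the graded dual of $U_q(\mathfrak n)$, and the $c_r$ are nonzero constants. Second, let $f$ be the matrix coefficient between the extremal vectors of weights $\omega_{i_1}$ and $s_{i_m}\cdots s_{i_1}\omega_{i_1}$ in the fundamental representation. Then exactly one term of the sum is nonzero, and it has $r_1=1$. Both facts hold for any reduced word.

The functional $f(E_{i_1}\,\cdot\,)$ then gives a nonzero multiple of the same monomial with $r_1=0$. Hence $e^{a_1}\in\mathbb T_B$. Subtracting it, we see that $\mathbb T_B$ contains the sums for the word $(i_2,\dots,i_m)$. By induction, it contains every $e^{a_k}$. Since $\mathcal W$ is a core, $B$ commutes with the self-adjoint operators $e^{a_k}$. If $B$ also commutes with the $\mathbf K_j^{\I t}$, it lies in the commutant of $M_+$. The bicommutant theorem finishes the proof.
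\end{proof}

Write $(a_k,h_+)$ and $(c_l,h_-)$ for the coordinates~\eqref{sorted} of $M_+$ and $M_-$. Define
$$
\mathcal R=\Biggl(\prod_{l=1}^m\ \prod_{k:\,i_k=i_l}\varphi_{d_{i_l}}(c_l+a_k)\Biggr)e^{2\I(h_-,h_+)/\hbar}\in M_-\vt M_+,
$$
with indices increasing from left to right. This is the cluster factorization of the universal $R$-matrix, compare~\cite{SS19,Ip18}. The quantization of $G_{>0}$ is related to $M_\pm$ by the formula familiar from the Drinfeld double.

\begin{prop}\label{double}
Let $(M,\Delta)$ be the quantization of $G_{>0}$ built from the word $\bi\bi^T$, and let $\iota\colon M\to M_+\vt M_-$ be the concatenation map. Then
$$
(\iota\otimes\iota)\Delta(x)=\mathcal R_{23}\,\Sigma_{23}\bigl((\Delta_+\otimes\Delta_-)\iota(x)\bigr)\,\mathcal R_{23}^{-1},
$$
where $\Sigma_{23}$ exchanges the two middle tensor factors.
\end{prop}

\begin{proof}
Compute $\Delta$ by a chain $\bi\bi^T\bi\bi^T\rightsquigarrow\bi\bi\bi^T\bi^T\rightsquigarrow\bi\bi^T$. By~\eqref{local}, the second part gives $\Delta_+\otimes\Delta_-$.

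In the first part we move the letters $-i_1,-i_2,\dots$ of the middle subword $\bi^T\bi$ to the right, one after another. Only an exchange $(-j,j)\to(j,-j)$ requires a mutation. The mutated coordinate is the sum of the parameters of the two letters, and the linear part lets each letter keep its parameter. Apart from a contribution of the first factor, these parameters are
$$
a_k+(\alpha_{i_k},h_-)\qquad\text{and}\qquad c_l-(\alpha_{i_l},h_-).
$$
So the quantum dilogarithms that occur are those in $\mathcal R$, in the same order. For the subword $\bi\bi^T$, concatenation gives instead the parameters $a_k$ and $c_l-(\alpha_{i_l},h_++h_-)$. Conjugation by $e^{2\I(h_-,h_+)/\hbar}$ takes these to the displayed ones, and fixes all remaining variables.
\end{proof}

\section{Example for $\g=\mathfrak{sl}_2$}

Take the word $(1,-1)$ and put $\eta=(\alpha,h)/2$. The brackets are $\{a,c\}=0$ and $\{a,\eta\}=\{c,\eta\}=\frac12$. Hence $M\simeq B(L^2(\R))\vt L^\infty(\R)$, with center generated by $a-c$. The product~\eqref{sorted} is the matrix
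$$
\begin{pmatrix}x_{11}&x_{12}\\x_{21}&x_{22}\end{pmatrix}
=\begin{pmatrix}e^{\eta}+e^{a+c-\eta}&e^{a-\eta}\\e^{c-\eta}&e^{-\eta}\end{pmatrix}.
$$
On Gaussian vectors its entries satisfy the relations of quantum $SL_2$, for instance
$$
x_{22}x_{12}=q\,x_{12}x_{22},\qquad x_{12}x_{21}=x_{21}x_{12},\qquad x_{22}x_{11}-q\,x_{12}x_{21}=1.
$$
The comultiplication comes from the three moves
$$
(1,-1,1,-1)\to(1,1,-1,-1)\to(1,-1,-1)\to(1,-1).
$$
Only the first affects $\eta$. With $z=c\otimes1+1\otimes a$, Proposition~\ref{double} gives
$$
\Delta(x_{22})=\varphi_1(z)\,(x_{22}\otimes x_{22})\,\varphi_1(z)^{-1}=x_{22}\otimes x_{22}\dotplus x_{21}\otimes x_{12}.
$$
Finally, $L=R=(1+b^{-2})(a+c-2\eta)$, so the Haar weight has density
$$
(x_{12}x_{21})^{1+b^{-2}}
$$
with respect to the trace. For the Borel subgroup, the left and right Haar weights have densities $e^{(1+b^{-2})(a-2\eta)}$ and $e^{(1+b^{-2})a}$, and the scaling constant is $e^{-2\pi(b+b^{-1})^2}$.

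\end{document}
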